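\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\zz}{\mathbb Z}\newcommand{\rr}{\mathbb R}
\newcommand{\pp}{\mathbb P}\newcommand{\ee}{\mathbb E}
\newcommand{\fh}{\mathfrak h}\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\sL}{\mathsf L}\newcommand{\sM}{\mathsf M}\newcommand{\sD}{\mathsf D}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[KPZ universality for interacting quantum chains]{KPZ universality for interacting quantum chains with several conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

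\begin{abstract}
We consider $m$ coupled spin chains in which particles hop with a bias, lose phase coherence, and interact through an arbitrary finite-range Hamiltonian which conserves the number of particles on each chain. We show that, near the infinite temperature state, the $m$ height functions converge under 1:2:3 scaling to KPZ fixed points driven by independent directed landscapes. The couplings are fixed and may be large, and no integrability is assumed. As consequences we obtain Baik--Rains counting statistics and, in an iterated limit, the joint law of the max and the argmax of the Airy$_2$ process minus a parabola. The proof uses analyticity in the strength of the interaction. Each Taylor coefficient is shown to vanish in the limit, by comparing two exponents for non-intersecting Brownian paths.
\end{abstract}

\maketitle

\section{Introduction and main results}

Consider $m$ parallel chains of spins $\frac12$, and think of an up spin as a particle. The particles jump along their own chain with a bias, they are subject to dephasing, and they interact through a Hamiltonian. Without the Hamiltonian this is a family of independent exclusion processes. With it, the system is an open quantum many-body system with $m$ conserved charges, for which one has in general no exact formulas and no monotone coupling. Our goal is to show that its fluctuations are still those of the Kardar--Parisi--Zhang (KPZ) class, and that the $m$ charges decouple. We begin by recalling the limiting objects.

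\subsection{The Airy process and the KPZ fixed point}

Let $\cA_2$ be the Airy$_2$ process, and let $\mathcal M$ and $\mathcal T$ be the maximum of $\cA_2(x)-x^2$ and its almost surely unique location \cite{Joh03,CH14,MQR13}. Nguyen and Remenik \cite{NR17} proved that $(\mathcal M,\mathcal T)$ governs the extreme statistics of three models of non-intersecting Brownian paths. They pointed to the universality of the Airy$_2$ process as a central open problem. Their models are systems of free fermions, and we are interested in what survives when the particles interact.

The natural setting is that of the KPZ fixed point. Encode $\eta\in\{0,1\}^\zz$ by a height function with $h(x+1)-h(x)=2\eta(x)-1$. In the totally asymmetric simple exclusion process (TASEP) each local maximum of $h$ drops by $2$ at rate $1$. Put
\[\fh^N(t,x)=N^{-1/3}\big[h_{2Nt}(2N^{2/3}x)+Nt\big].\]
Suppose that $\fh^N(0,\cdot)$ converges locally uniformly to $\fh_0$, with a uniform linear upper bound. Then \cite{MQR21,NQR20} show that $\fh^N$ converges, jointly at finitely many times and locally uniformly in space, to the \emph{KPZ fixed point}
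\begin{equation}\label{eq:fp}
\fh(t,x)=\sup_{y\in\rr}\{\fh_0(y)+\cL(y,0;x,t)\}.
\end{equation}
Here $\cL$ is the directed landscape \cite{DOV22}, and $\cL(0,0;x,1)$ has the law of $\cA_2(x)-x^2$.

\subsection{Driven spin ladders}

We place the chains on a ring $\zz_R$ with $R=\lceil N^2\rceil$, which is much larger than the distance travelled by any signal in time $O(N)$. Let $\Omega$ be the set of $m$-tuples $h=(h^1,\dots,h^m)$ of height functions with $R$-periodic increments and $h^\alpha(0)\in2\zz$. The Hilbert space is $\ell^2(\Omega)$, with basis $(e_h)$. Thus we keep the spins together with one integer for each chain, which counts the transported charge.

Let $J$ be a proper interval of the ring. An operator on the spins in $J$ which conserves the number of particles on each chain acts on $\ell^2(\Omega)$ by leaving the heights outside $J$ unchanged. These operators form an algebra $\cA_J$. Examples are the occupation number $n^\alpha_x$, and the operator $V^\alpha_{xy}$ which moves a particle of chain $\alpha$ from $x$ to $y$ and vanishes if this is impossible.

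Write $\sD[V]O=V^*OV-\frac12(V^*VO+OV^*V)$. Observables evolve by $P'_t=e^{t\sL'}$, where $\sL'$ is the Lindblad generator
\begin{equation}\label{eq:model}
\sL'=\sum_x\mathrm i[H_x,\cdot\,]+\sum_{\alpha,x,y}p_\alpha(y-x)\sD[V^\alpha_{xy}]+\gamma\sum_{\alpha,x}\sD[n^\alpha_x]+\sum_x\sum_{j=1}^k\sD[U_{x,j}].
\end{equation}
We fix an integer $k$, put $J_x=[x-k,x+k]$, and make two assumptions.
\begin{itemize}
\item[(A)] The dephasing rate $\gamma$ is positive. Each $p_\alpha\ge0$ is supported in $[-k,k]\setminus\{0\}$, its support generates $\zz$, and $d_\alpha:=\sum_zzp_\alpha(z)>0$. None of these depend on $N$.
\item[(B)] The operators $H_x=H_x^*$ and $U_{x,j}$ belong to $\cA_{J_x}$ and have norm at most $k$. Moreover $\sum_j[U_{x,j},U_{x,j}^*]=0$ for each $x$.
\end{itemize}
A negative drift $d_\alpha$ is reduced to a positive one by exchanging particles and holes. Since $k$ is arbitrary, (B) is not a smallness condition. It allows the XXZ chain, non-integrable ladders, and bounded random fields. The operators $U_{x,j}$ allow classical interactions as well, such as exchanges on one chain at a rate which depends on the other chains.

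An initial state is a density matrix $\varrho_N$ on the span of $\{e_h:h(0)=0\}$. We call a sequence of states \emph{admissible} if
\begin{equation}\label{eq:adm}
\sup_N\,2^{mR}\tr\varrho_N^2<\infty .
\end{equation}
The basic example is the maximally mixed state. Conditioning it on an event of probability bounded below, for instance that the rescaled heights stay close to given continuous functions on a compact set, gives another one. Coherences are allowed.

\subsection{Convergence and decoupling}

Fix $0\le t_1<\dots<t_q$. Start from $\varrho_N$, and at each time $2Nt_i$ measure the system in the basis $(e_h)$. Call the outcome $h_{2Nt_i}$, interpolate linearly in space, and set
\[\fh^{N,\alpha}(t_i,x)=N^{-1/3}\big[h^\alpha_{2Nt_i}(2N^{2/3}x)+d_\alpha Nt_i\big].\]

\begin{thm}\label{thm:main}
Assume (A) and (B). Let $(\varrho_N)$ be admissible, and suppose that the rescaled outcome of a measurement at time $0$ converges in distribution, locally uniformly, to $(\fh^1_0,\dots,\fh_0^m)$. Then the functions $\fh^{N,\alpha}(t_i,\cdot)$ converge jointly in distribution, locally uniformly, to
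\[\fh^\alpha(t_i,x)=\sup_{y\in\rr}\{\fh^\alpha_0(y)+\cL^\alpha(y,0;x,d_\alpha t_i)\}.\]
Here $\cL^1,\dots,\cL^m$ are independent directed landscapes, independent of the initial data, and the right hand side is read as $\fh_0^\alpha(x)$ if $t_i=0$.
\end{thm}

The limit sees only the drifts $d_\alpha$. Note that all $m$ modes have zero velocity, so the independence is not caused by the modes moving apart.

\begin{cor}\label{cor:eq}
Start from the maximally mixed state and let $t>0$. The variables $(d_\alpha t)^{-1/3}\fh^{N,\alpha}(t,0)$, $\alpha=1,\dots,m$, converge to independent Baik--Rains variables \cite{BR00}. The covariance of $\fh^{N,\alpha}(t,x)-\fh^{N,\alpha}(t,x')$ and $\fh^{N,\beta}(0,y)-\fh^{N,\beta}(0,y')$ converges to that of the stationary KPZ fixed point if $\alpha=\beta$, and to $0$ otherwise.
\end{cor}

The second statement says that the smeared spin correlation matrix becomes diagonal, with entries given by the scaling function of \cite{PS04}.

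\subsection{Location of the maximum}

For $\Theta\ge1$ consider the following smooth domain wall. The state is diagonal with independent spins. The increments of each $h^\alpha$ have mean $-\frac12\Theta N^{-1/3}\operatorname{sgn}(x)$ for $|x|\le2\Theta N^{2/3}$, and mean zero elsewhere. Let $\mathcal M^\alpha_{N,\Theta}$ be the maximum of $\fh^{N,\alpha}(1,\cdot)$ on $[-\Theta,\Theta]$, and let $\mathcal T^\alpha_{N,\Theta}$ be any point where it is attained.

\begin{cor}\label{cor:argmax}
Suppose that $d_\alpha=1$ for all $\alpha$. As $N\to\infty$ and then $\Theta\to\infty$, the pairs $(\mathcal M^\alpha_{N,\Theta},\mathcal T^\alpha_{N,\Theta})$ converge in distribution to $m$ independent copies of $(\mathcal M,\mathcal T)$.
\end{cor}

\subsection{Earlier work and method}

Exclusion processes with coherent transport were studied in \cite{TWV12}, and a connection between noisy spin chains and the KPZ equation was proposed in \cite{JKB20}. Without a Hamiltonian the nearest-neighbor model is integrable \cite{EP20}, and its diagonal part is ASEP, which converges to the KPZ fixed point \cite{ACH24}. For several conservation laws, the decoupling of the KPZ modes is a basic prediction of nonlinear fluctuating hydrodynamics \cite{vB12,Spo14}; see \cite{RDKKS24} for the case of equal velocities. The rigorous results we know of concern weak asymmetry \cite{BFS21,CGMO25} or integrable models \cite{CGHSU22}. What we claim as new is the treatment of coherent interactions, and of several interacting species, at fixed asymmetry.

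The theorem has limitations. It concerns half filling and states close to equilibrium, so a sharp domain wall is not covered. Under (B) the macroscopic current of each species depends only on its own density, so we do not prove decoupling for systems with coupled Euler equations. The bias and the dephasing are essential, and we say nothing about the closed Heisenberg chain.

We compare $\sL'$ with independent TASEPs through Duhamel's formula and a sector condition. This strategy is due to Quastel and Sarkar \cite{QS23}, who also related the gradient of the TASEP semigroup to an argmax. It has roots in \cite{Var95,Set03,QV07}, and it yields convergence for exclusion processes in a perturbative regime around TASEP (see the account in \cite{DZ24}). At fixed coupling the sector bound gives an error of order one, so a further mechanism is needed.

The mechanism is the following. An observable evolved by TASEP depends on the height function only near points which look like maxima on many scales. One evolved by the adjoint dynamics depends on it only near points which look like minima. The two kinds of points rarely coincide. Quantitatively, two Brownian paths stay below a third one for time $\ell$ with probability of order $\ell^{-3/4}$, while three paths stay ordered with probability of order $\ell^{-3/2}$. We use this to show that each term of the Dyson series vanishes in the limit. Analyticity then takes us to arbitrary coupling, beyond the radius of convergence given by the sector bound. Sets of near-maximizers play a related role in \cite{DZ24}, and the use of two stationary profiles in Lemma \ref{lem:local} follows \cite{BBS20}.

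\subsection*{Outline}
Section \ref{sec:comp} states the comparison theorem and derives the results above from it. Section \ref{sec:proof} proves the comparison theorem, given an estimate for TASEP which is established in Section \ref{sec:tasep}.

\section{Comparison with independent TASEPs}\label{sec:comp}

Constants $c,C>0$ do not depend on $N$. A quantity is \emph{negligible} if it is $O(N^{-D})$ for every $D$. An event is \emph{overwhelming} if its complement has negligible probability. We write $\nu$ for the uniform law on $\{h\in\Omega:h(0)=0\}$.

\subsection{The reference dynamics}

Let $Q^\alpha_x=1-(V^\alpha_{x-1,x})^*V^\alpha_{x-1,x}$, which is a diagonal projection, and define
\[\Gamma^\alpha_xO=(V^\alpha_{x-1,x})^*OV^\alpha_{x-1,x}+Q^\alpha_xOQ^\alpha_x,\qquad
\Delta^\alpha_xO=n^\alpha_xOn^\alpha_x+(1-n^\alpha_x)O(1-n^\alpha_x).\]
These maps fix the identity and are contractions in operator norm. Our reference generator is
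\[\sL=\sum_{\alpha,x}d_\alpha(\Gamma^\alpha_x-1)+\sum_{\alpha,x}(\Delta^\alpha_x-1),\qquad P_t=e^{t\sL}.\]
Thus $P_t$ is the average of a product of these maps, applied at the rings of Poisson clocks. We identify diagonal operators with functions on $\Omega$. On these, $\sL$ generates $m$ independent TASEPs with rates $d_\alpha$.

Given $\vartheta\in\rr^m$, consider matrices $O(h,h')$ which get multiplied by $e^{2\mathrm i\vartheta_\alpha}$ when both $h^\alpha$ and $h'^\alpha$ are raised by $2$. They form a Hilbert space with norm
\[\|O\|^2=\ee_\nu\|Oe_h\|^2_{\ell^2}.\]
This is a sum over pairs $(h,h')$ modulo simultaneous vertical shifts. Hence left and right multiplication by elements of $\cA_J$ are bounded and have the usual adjoints. Adjoints of maps such as $\sL$ refer to this inner product. None of our constants depend on $\vartheta$.

Let $\bar O^x$ be the average of $X^*OX$ over the unitary group of $\cA_{J_x}$. This is the orthogonal projection onto the matrices which commute with $\cA_{J_x}$. On functions it averages over the \emph{class} of $h$ at $x$, that is, over all rearrangements of the particles of each chain inside $J_x$. Since it is self-adjoint and preserves diagonal matrices, it commutes with taking the diagonal. Put
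\[\cE(O)=\sum_x\|O-\bar O^x\|^2.\]
We call a map $K$ \emph{balanced at $x$} if $KO=\sum_iX_iOY_i$ with $X_i,Y_i\in\cA_{J_x}$, and $K1=K^*1=0$. Such a map and its adjoint vanish on matrices which commute with $\cA_{J_x}$.

\begin{lem}\label{lem:sector}
We have $\sL'=\sL+\sM$ with $\sM=\sum_xK_x$, where the $K_x$ are balanced at $x$ and uniformly bounded. Moreover
\begin{equation}\label{eq:sector}
|\langle F,\sM O\rangle|\le C\cE(F)^{1/2}\cE(O)^{1/2},\qquad
\operatorname{Re}\langle O,\sL O\rangle\le-c\cE(O),\qquad\operatorname{Re}\langle O,\sL'O\rangle\le-c\cE(O).
\end{equation}
\end{lem}

\begin{proof}
We have $\Gamma^\alpha_x-1=\sD[V^\alpha_{x-1,x}]+\sD[Q^\alpha_x]$, $\Delta^\alpha_x-1=2\sD[n^\alpha_x]$ and $\sD[V]^*1=[V,V^*]$. So all terms of $\sL$ and $\sL'$, other than the hopping terms, are balanced.

For the hopping terms we use the cycle decomposition \cite{Var95}, dropping the index $\alpha$. Let $C_{x,z}$ be the sum of $\sD[V_{x,x+z}]$ and the $|z|$ terms $\sD[V]$ for the nearest-neighbor jumps leading back from $x+z$ to $x$. Since $[V_{xy},V_{xy}^*]=n_y-n_x$, this map is balanced at $x$. Let $S_\pm=\sum_x\sD[V_{x,x\pm1}]$, so that $S_++S_-=\sum_xC_{x,1}$. Then $\sum_x\sD[V_{x,x+z}]$ equals $zS_+$ plus a sum of balanced maps. Summing against $p_\alpha(z)$ gives the first claim. The first inequality follows from $\langle F,K_xO\rangle=\langle F-\bar F^x,K_x(O-\bar O^x)\rangle$.

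Each of $\sL$ and $\sL'$ is a Lindblad generator whose jump operators $V_j$ satisfy $\sum_j[V_j,V_j^*]=0$. For such a generator, expanding the squares shows that minus twice the real part of its quadratic form equals both $\sum_j\|[V_j,O]\|^2$ and $\sum_j\|[V_j^*,O]\|^2$. The algebra $\cA_{J_x}$ is generated by occupation numbers and nearest-neighbor transpositions. By (A), each such transposition is a polynomial in nearby occupation numbers, jump operators and their adjoints. The Leibniz rule therefore bounds $\|O-\bar O^x\|\le\sup_X\|[X,O]\|$, with $X$ unitary in $\cA_{J_x}$, by a constant times a sum of nearby commutators. This gives the last two inequalities.
\end{proof}

\subsection{The comparison theorem}

Fix $T>0$, finitely many $\theta_l\in\rr$, and chains $\alpha_l$. For $s_l\in[0,TN]$ and integers $|y_l|\le TN^{2/3}$ define
\begin{equation}\label{eq:g}
g(h)=\ee_h\exp\Big(\mathrm iN^{-1/3}\sum_l\theta_l\,h^{\alpha_l}_{s_l}(y_l)\Big),
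\end{equation}
where the expectation is for the independent TASEPs started from $h$. This function belongs to one of our Hilbert spaces, and $\|g\|\le1$.

\begin{thm}\label{thm:comp}
For every sequence of such functions $g$ and times $t\le TN$, we have $\|P'_tg-P_tg\|\to0$ as $N\to\infty$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\epsilon_i$ be a function of the form \eqref{eq:g} with all $s_l=0$. The expectation of $\prod_i\epsilon_i(h_{2Nt_i})$ equals $\tr(\varrho_NP'_{2Nt_1}g_1')$, where $g'_q=\epsilon_q$ and $g_i'$ is $\epsilon_i$ times the diagonal of $P'_{2N(t_{i+1}-t_i)}g'_{i+1}$. Define $g_i$ in the same way using $P$. By the Markov property each $g_i$ has the form \eqref{eq:g}.

All the maps involved are contractions, so Theorem \ref{thm:comp} and backward induction give $\|P'_{2Nt_1}g_1'-P_{2Nt_1}g_1\|\to0$. By \eqref{eq:adm} and Cauchy--Schwarz, $|\tr(\varrho_NO)|\le C\|O\|$. So the characteristic functions of the measured heights are asymptotically those of independent TASEPs started from the diagonal of $\varrho_N$.

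The same bound shows that an event $E$ concerning the increments of $h_{2Nt_i}$, or of the initial data, has probability at most $C\nu(E)^{1/2}$. This gives tightness in space, and it shows that the linear growth bound needed for \eqref{eq:fp} holds with probability close to one. With overwhelming probability the ring and the line cannot be distinguished on our scales. The result now follows from \eqref{eq:fp}, applied conditionally on the initial data.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:eq} and \ref{cor:argmax}]
In the maximally mixed state the $\fh_0^\alpha$ are independent two-sided Brownian motions with diffusion coefficient $2$. The fixed point then has Baik--Rains marginals at the origin \cite{MQR21}. The increments of $h_t$ have law $\nu$ at every time, so the products in Corollary \ref{cor:eq} are uniformly integrable. This proves the first corollary.

The smooth domain wall is admissible, with $\fh_0^\alpha(y)=B^\alpha(y)-\Theta\min(|y|,\Theta)$ for independent Brownian motions $B^\alpha$. By \cite[Cor.~10.7]{DOV22}, almost surely
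\[|\cL(y,0;x,1)+(x-y)^2|\le C\log^2(2+|x|+|y|)\]
with a random constant. For $|x|\le\Theta$ we have $\Theta\min(|y|,\Theta)+(x-y)^2\ge(x^2+y^2)/4$. Hence $\fh^\alpha(1,x)\le C-x^2/8$ on $[-\Theta,\Theta]$, with a random $C$ independent of $\Theta$. By continuity of $\cL^\alpha$, also $\fh^\alpha(1,\cdot)\to\cL^\alpha(0,0;\cdot,1)$ locally uniformly as $\Theta\to\infty$. The limit has a unique maximizer, and the second corollary follows.
\end{proof}

\section{Proof of the comparison theorem}\label{sec:proof}

\subsection{Reduction to Taylor coefficients}

For functions of $s\in[0,t]$ and for $\mu\ge0$ put
\[\tn u^2=\sup_s\|u(s)\|^2+\int_0^t\cE(u(s))\,ds,\qquad
\cG_\mu\xi(s)=\int_0^se^{-\mu r}P_r\xi(s-r)\,dr.\]
Let $\|\xi\|_{-1}$ be the best constant in $|\langle F,\xi\rangle|\le\|\xi\|_{-1}\cE(F)^{1/2}$. Differentiating $\|\cG_\mu\xi(s)\|^2$ and using \eqref{eq:sector} gives
\begin{equation}\label{eq:energy}
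\tn{\cG_\mu\xi}^2\le C\int_0^t\|\xi(s)\|_{-1}^2\,ds,\qquad\tn{\cG_0\sM u}\le C\tn u .
\end{equation}

By \eqref{eq:sector} there is a connected complex neighborhood of $[0,1]$, independent of $N$, on which $\operatorname{Re}\langle O,(\sL+z\sM)O\rangle\le0$. So for any unit vectors $F_N$, the entire functions
\[z\longmapsto\langle F_N,(e^{t(\sL+z\sM)}-e^{t\sL})g\rangle\]
are bounded by $2$ there. They vanish at $0$, and their $n$-th Taylor coefficient is $\langle F_N,u_n(t)\rangle$, where
\[u_0(s)=P_sg,\qquad u_n=\cG_0\sM u_{n-1}.\]
We will prove that
\begin{equation}\label{eq:goal}
\|u_n(t)\|\longrightarrow0\qquad\text{for each fixed }n\ge1.
\end{equation}
By Montel's theorem and the identity theorem, these functions then tend to $0$ at $z=1$. This is Theorem \ref{thm:comp}.

\subsection{Three estimates}

From now on $n$ is fixed, and $b$ and $a$ denote small positive powers of $N$. The exponent in an expression $b^C$ depends only on $n$.

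Consider one TASEP with rate $1$. A ring of the clock at $z$ replaces $h(z)$ by $\max\{h(z-1),h(z+1)\}-1$. For two height functions $h$ and $\phi$, applying this rule to either of them turns $\max_x(h+\phi)$ into $\max_{x\ne z}(h+\phi)$. Therefore
\begin{equation}\label{eq:var}
h_s(y)=\max_x\{h_0(x)+\phi^{s,y}(x)\},
\end{equation}
where $\phi^{s,y}$ is obtained by running the clocks backwards from $-|\cdot-y|$. It is independent of $h_0$ and has the law of TASEP at time $s$ from this wedge.

For $s=O(N)$, with overwhelming probability no influence travels a distance $R/4$. On that event \eqref{eq:var} holds on the ring, with $\phi^{s,y}$ evolved on $\zz$ and the maximum taken over the period $|x-y|<R/2$. We take all maxima over this period, and define
\[\cN^{s,y}(h)=\{x:h(x)+\phi^{s,y}(x)\ge\max(h+\phi^{s,y})-4b\},\qquad
\Pi^{s,y}_x(h)=\pp\big(x\in\cN^{s,y}(h)\,\big|\,h\big).\]
Under $\nu$ this set lies within $R/4$ of $y$ with overwhelming probability, so the ends of the period play no role. Lemma \ref{lem:few} below shows that, with overwhelming probability,
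\begin{equation}\label{eq:few}
|\cN^{s,y}(h)|\le b^5 .
\end{equation}

We need also a weight associated with the adjoint dynamics. If $h^\beta$ has a local minimum at $x$, let $h^{\beta,x}$ be obtained by raising it by $2$, and set $D^\beta_xf(h)=f(h^{\beta,x})-f(h)$. Otherwise set $D^\beta_xf(h)=0$. On functions, $\sL^*=\sum_{\beta,x}d_\beta D^\beta_x$. Define
\[w^\beta_x=D^\beta_xP_a^*\Big(\tfrac12\sum_{y=1}^Rh^\beta(y)\Big).\]
This is the expected number of sites affected at time $a$ by a flip at $x$. Let $W^\beta_x(h)$ be the maximum of $w^\beta_{x'}(h')$ over $x'\in J_x$ and $h'$ in the class of $h$ at $x$. It depends only on $h^\beta$. Put $W_x=\sum_\beta W_x^\beta$.

The first estimate controls long time lags in Duhamel's formula.

\begin{lem}\label{lem:long}
Let $\xi(s)=\sum_x\xi_x(s)$, where each $\xi_x(s)$ is diagonal and has zero average over each class at $x$. Then for $\mu=a^{-2}$,
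\[\tn{(\cG_0-\cG_\mu)\xi}^2\le C\int_0^t\sum_x\ee_\nu\big[(\min\{W_x,1\}+a^{-1})|\xi_x(s)|^2\big]ds .\]
\end{lem}

The second one describes what short lags can produce. Given $A\ge100$ and $\delta>0$, define scales by
\[b_1=N^\delta,\qquad a_j=b_j^A,\qquad b_{j+1}=a_j^8 .\]
Let $\Delta=\prod_{\alpha,x}\Delta^\alpha_x$. Put $v_0=u_0$ and
\begin{equation}\label{eq:v}
v_j(s)=\int_0^{s\wedge a_j^3}P_r\big(e^{-r/a_j^2}\Delta+1-\Delta\big)\sM v_{j-1}(s-r)\,dr .
\end{equation}

\begin{lem}\label{lem:short}
Let $0\le j\le n$ and $b=b_{j+1}$. Then
\[\int_0^t\|K_xv_j(s)e_h\|_{\ell^2}^2\,ds\le b^CN^{-2/3}\sum_l\int_0^{CN}\Pi^{s,y_l}_x(h^{\alpha_l})^2ds+\varepsilon_x(h),\]
where $\ee_\nu\varepsilon_x$ is negligible. If $j\ge1$, then also $\|v_j(t)\|\le b^CN^{-1/3}$.
\end{lem}

The third says that $\Pi_x$ and $W_x$ live on essentially different configurations.

\begin{prop}\label{prop:sing}
Suppose that $b^{100}\le a\le N^{1/100}$. Then for every $\alpha$ and $y$,
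\[\int_0^{CN}\sum_x\ee_\nu\big[(\min\{W_x,1\}+a^{-1})\Pi_x^{s,y}(h^\alpha)^2\big]ds\le b^Ca^{-1/150}N^{2/3}.\]
\end{prop}

\begin{proof}[Proof of \eqref{eq:goal}]
The maps $\Gamma^\alpha_x$ and $\Delta^\alpha_x$ preserve the difference $h-h'$ of a matrix entry. This has two consequences.

First, $\Delta$ commutes with $\sL$, and the dephasing part of $\sL$ gives $\|P_r(1-\Delta)\|\le e^{-r}$. Since $\|\sM\|\le CR$ and $\cE(O)\le R\|O\|^2$, it follows from \eqref{eq:v} that
\[\cG_0\sM v_{j-1}-v_j=(\cG_0-\cG_\mu)\Delta\sM v_{j-1},\qquad\mu=a_j^{-2},\]
up to an error which is negligible in $\tn\cdot$.

Second, the nonzero entries of $K_xv_{j-1}$ have $h=h'$ outside $j$ of the intervals $J_z$. So $\xi_x=\Delta K_xv_{j-1}$ is exactly the diagonal of $K_xv_{j-1}$. Its class averages vanish because $K_x$ is balanced, and $|\xi_x(h)|\le\|K_xv_{j-1}e_h\|_{\ell^2}$.

Apply the three estimates with $b=b_j$ and $a=a_j$. They give
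\[\tn{\cG_0\sM v_{j-1}-v_j}^2\le b_j^{\,C-A/150},\qquad 1\le j\le n.\]
Choose $A$ so that this exponent is negative. Then choose $\delta$ so small that $a_n\le N^{1/100}$ and that the last bound of Lemma \ref{lem:short} gives $\|v_n(t)\|\to0$. Since
\[u_n-v_n=\sum_{j=1}^n(\cG_0\sM)^{n-j}(\cG_0\sM v_{j-1}-v_j),\]
\eqref{eq:energy} yields $\tn{u_n-v_n}\to0$, which finishes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{lem:long}}

We start with a gradient estimate. Fix $\beta$, and consider families $\zeta=(\zeta_x(h))$ which vanish unless $x$ is a local minimum of $h^\beta$. At such a point define
\[(\mathbf L\zeta)_x(h)=\sum_{\alpha,z}{}'\,d_\alpha D^\alpha_z\zeta_x(h)+d_\beta\big[\zeta_{x-1}(h^{\beta,x})+\zeta_{x+1}(h^{\beta,x})-\zeta_x(h)\big],\]
where the sum omits $(\beta,x)$ and $(\beta,x\pm1)$. In words, a marked corner which flips passes its mark to the corners it creates, as in the geodesic tree of the corner growth model. We have
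\[D^\beta\sL^*f=\mathbf LD^\beta f,\qquad\sum_x(\mathbf L\zeta)_x=\sL^*\sum_x\zeta_x .\]
For the first identity, note that the flips in the primed sum commute with $D_x^\beta$, that $D^\beta_xD^\beta_x=-D^\beta_x$, and that $D_x^\beta D^\beta_{x\pm1}f(h)=D^\beta_{x\pm1}f(h^{\beta,x})$ because neighbors cannot both be local minima. The second identity follows from the same observations.

The off-diagonal entries of $\mathbf L$ are nonnegative, so $e^{a\mathbf L}$ is a positive kernel. Applying the first identity to $\frac12\sum_yh^\beta(y)$ shows that its total mass is $w^\beta_x$. By Cauchy--Schwarz, the second identity, and invariance of $\nu$,
\begin{equation}\label{eq:grad}
|D^\beta_xP_a^*f|^2\le w^\beta_x\,\mathsf e^\beta_x,\qquad
\mathsf e^\beta:=e^{a\mathbf L}|D^\beta f|^2,\qquad
\sum_x\ee_\nu\mathsf e^\beta_x=\sum_x\|D^\beta_xf\|^2\le C\cE(f).
\end{equation}
Also, at any time $r\le a$ the corresponding weight is at most $Ca$, since the set of affected sites spreads at bounded rate.

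For functions $\zeta_x$ write $\partial\zeta=\sum_x(\zeta_x-\bar\zeta_x^x)$, so that $\|\partial\zeta\|_{-1}^2\le\sum_x\|\zeta_x\|^2$. Any two elements of a class at $x$ are joined by a bounded number of flips inside $J_x$. To compute $\|\cdot\|_{-1}$ for a diagonal matrix it suffices to test against functions $f$. So \eqref{eq:grad} gives
\begin{equation}\label{eq:weighted}
\|P_a\partial\zeta\|_{-1}^2\le C\sum_x\ee_\nu[W_x|\zeta_x|^2],\qquad
\|P_r\partial\zeta\|_{-1}^2\le Ca\sum_x\|\zeta_x\|^2\quad(r\le a).
\end{equation}

Now write $\xi=\partial\zeta'+\partial\zeta$ with $\zeta'_x=\xi_x\mathbf 1_{W_x>1}$ and $\zeta_x=\xi_x\mathbf 1_{W_x\le1}$. The contribution of $\zeta'$ is bounded directly by \eqref{eq:energy}. For $\zeta$, let $\mathsf S_r$ denote delay by time $r$, which does not increase $\tn\cdot$. Then
\begin{align*}
(\cG_0-\cG_\mu)\partial\zeta&=\int_0^\infty\mu e^{-\mu r}\,\mathsf S_r\cG_0P_r\partial\zeta\,dr\\
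&=\int_0^a\mu e^{-\mu r}\,\mathsf S_r\cG_0P_r\partial\zeta\,dr+e^{-\mu a}\,\mathsf S_a(\cG_0-\cG_\mu)P_a\partial\zeta .
\end{align*}
Apply \eqref{eq:energy} and \eqref{eq:weighted} to the two terms, and use $\mu^2a^3=a^{-1}$. \qed

\subsection{Proof of Lemma \ref{lem:short}}

Expanding \eqref{eq:v}, we write $v_j(s)$ as an integral over lags $r_1,\dots,r_j$, and a sum over sites $x_1,\dots,x_j$, of
\[\hat P_{r_j}K_{x_j}\cdots\hat P_{r_1}K_{x_1}P_{s'}g,\qquad s'=s-\sum_ir_i .\]
Here $\hat P_{r_i}=P_{r_i}(e^{-r_i/a_i^2}\Delta+1-\Delta)$, and $\sum_ir_i\le\sqrt b$. By \eqref{eq:var}, up to a negligible error in operator norm, $P_{s'}g$ is the expectation of
\[G(h)=\exp\Big(\mathrm iN^{-1/3}\sum_l\theta_l\max(h^{\alpha_l}+\phi_l)\Big),\]
where $\phi_l$ has the law of $\phi^{d_{\alpha_l}(s'+s_l),y_l}$. Represent each $P_{r_i}$ by Poisson clocks. Fix these clocks, the $\phi_l$, and a configuration $h$. Let $\Lambda$ be the resulting product of maps, followed by $K_x$. It is bounded by a constant in operator norm, and $\Lambda1=0$.

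With overwhelming probability no site sees more than $b/C$ rings, and no chain of rings at neighboring sites has length $b/C$. Exceptional events contribute only negligible terms, because the number of summands is polynomial in $N$. So we assume that these bounds hold.

Write $\Lambda G=\sum_iX_iGY_i$, with $X_i$ and $Y_i$ products of local operators. Each $Y_ie_h$ is a combination of vectors $e_{h'}$ with $\|h'-h\|_\infty\le b$. So $(\Lambda G)e_h$ depends only on the values of $G$ at such $h'$. For these, the maximum of $h'^{\alpha_l}+\phi_l$ is attained in the set $S_l$ where $h^{\alpha_l}+\phi_l$ is within $2b$ of its maximum.

Define $\tilde G(h')$ by restricting the $l$-th maximum to $S_l$, and truncating it so that it stays within $b$ of its value at $h$. Then $(\Lambda G)e_h=(\Lambda\tilde G)e_h$. Since $\tilde G$ is uniformly within $CbN^{-1/3}$ of a constant,
\begin{equation}\label{eq:size}
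\|(\Lambda G)e_h\|_{\ell^2}\le CbN^{-1/3}.
\end{equation}

Say that an operator is supported on $S$ if it commutes with $\cA_J$ for every interval $J$ disjoint from $S$. Then $\tilde G$ is supported on $\bigcup_lS_l$. The dephasing maps do not enlarge supports. A map $\Gamma^\alpha_z$ fixes an operator whose support misses $\{z-1,z\}$, and $K_z$ annihilates an operator whose support misses $J_z$. Otherwise they enlarge the support by at most that interval.

It follows that $\Lambda\tilde G=0$ unless $x,x_1,\dots,x_j$ all lie within distance $b$ of $\bigcup_lS_l$. As $h^{\alpha_l}+\phi_l$ is $2$-Lipschitz, all these points then belong to
\[\cN=\bigcup_l\cN^{d_{\alpha_l}(s'+s_l),y_l}(h^{\alpha_l}).\]
So the sum of $\|(\Lambda G)e_h\|_{\ell^2}$ over $x_1,\dots,x_j$ is at most $CbN^{-1/3}|\cN|^j\mathbf 1_{x\in\cN}$.

Use \eqref{eq:few} and average over the clocks and the $\phi_l$. Then apply Cauchy--Schwarz to the integral over the lags, which has volume at most $b^j$, and change variables from $s$ to $s'$. This gives the first claim. The second follows from the same argument without the last map $K_x$. \qed

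\section{Near-maximizers and non-intersecting paths}\label{sec:tasep}

In this section we prove \eqref{eq:few} and Proposition \ref{prop:sing}. Until the last proof, $h$ denotes a single simple symmetric random walk, and $\psi$ an independent two-sided one with $\psi(0)=0$.

\subsection{TASEP near a maximizer}

The time at which TASEP started from $-|\cdot|$ reaches height $-(i+j)$ at the site $i-j$ is distributed as the largest eigenvalue of an $i\times j$ complex Wishart matrix \cite{Joh00}. For $i\asymp j$ and $\varepsilon\le1$, this eigenvalue deviates from $(\sqrt i+\sqrt j)^2$ by a relative amount $\varepsilon$ with probability at most $C\exp(-c\min\{i\varepsilon^{3/2},i^2\varepsilon^3\})$ \cite[Thm.~2]{LR10}. Hence, for $b^{10}\le s\le CN$, with overwhelming probability
\begin{equation}\label{eq:shape}
\Big|\phi^{s,y}(x)+\frac s2+\frac{(x-y)^2}{2s}\Big|\le bs^{1/3}\qquad\text{for all }|x-y|\le\tfrac34s .
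\end{equation}
For the remaining $x$ we have $\phi^{s,y}(x)+s/2\le-|x-y|/3$, since $\phi^{s,y}\le-|\cdot-y|$.

\begin{lem}\label{lem:local}
Let $b^{10}\le s\le CN$.
\begin{enumerate}
\item With overwhelming probability, $\cN^{s,y}(h)$ lies within $bs^{2/3}$ of $y$.
\item Let $|x-y|\le bs^{2/3}$ and $r\le b^{-5}s^{2/3}$. Uniformly over functions $f$, and up to a negligible error,
\[\pp\big(\phi^{s,y}(x+z)-\phi^{s,y}(x)\le f(z)\ \forall|z|\le r\big)\le2\,\pp\big(\psi(z)\le f(z)\ \forall|z|\le r\big).\]
\end{enumerate}
\end{lem}

\begin{proof}
Take $y=0$ and $h(0)=0$. With overwhelming probability $|h(x)|\le b^{1/4}|x|^{1/2}$ throughout the period. For $|x|\ge bs^{2/3}$, the loss $\min\{x^2/2s,|x|/3\}$ exceeds $2bs^{1/3}+b^{1/4}|x|^{1/2}+4b$. Comparing with the value at $0$ proves (1).

For (2), let $Z(u,v)$ be the height at time $s$ and site $v$ of TASEP started from the wedge at $u$, with common clocks for all $u$. Then $Z(0,\cdot)$ has the law of $\phi^{s,0}$. A wedge further to the right has more particles, and the common clocks preserve this order. So the increments of $Z(u,\cdot)$ are nondecreasing in $u$.

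Put $\kappa=b^2s^{-1/3}$. Using the same clocks, run two TASEPs $\chi^\pm$ from the stationary two-class measure with mean slopes $\pm\kappa$, normalized by $\chi_0^\pm(0)=0$. Then $\chi^\pm_s(v)=\max_u\{\chi^\pm_0(u)+Z(u,v)\}$. Let $|v|\le2bs^{2/3}$. By \eqref{eq:shape} and the random walk bound, with overwhelming probability the expression maximized for $\chi^+$ is at least $-s/2+b^4s^{1/3}/3$ at $u=v+\lceil\kappa s\rceil$. It is at most $-s/2+2bs^{1/3}$ for all $u\le0$. So its maximizers are positive, and by symmetry those for $\chi^-$ are negative.

Monotonicity of the increments of $Z$ now shows that on this interval the increments of $Z(0,\cdot)$ lie between those of $\chi^-_s$ and $\chi_s^+$. Therefore $Z(0,x+z)-Z(0,x)\ge\tilde\psi(z)$ for $|z|\le r$, where
\[\tilde\psi(z)=\chi_s^-(x+z)-\chi_s^-(x)\quad(z\ge0),\qquad\tilde\psi(z)=\chi_s^+(x+z)-\chi_s^+(x)\quad(z\le0).\]

The two-class measure has Bernoulli marginals and the following description \cite{Ang06,FM07}. Take a stationary queue with independent Bernoulli arrivals and services, whose time runs from right to left. The particles of $\chi^+$ are its service times, and those of $\chi^-$ are its departure times. Past departures are independent of future services, so the two halves of $\tilde\psi$ are independent random walks, each with drift $-\kappa$ away from $0$.

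The density of $\tilde\psi$ with respect to $\psi$ on $[-r,r]$ is $\exp O(\kappa|\psi(r)|+\kappa|\psi(-r)|+\kappa^2r)$. Since $\kappa\sqrt r\le b^{-1/2}$, it is at most $2$ with overwhelming probability.
\end{proof}

\begin{lem}\label{lem:few}
Let $\phi$ be any integer-valued function on an interval of length at most $R$. With overwhelming probability, uniformly in $\phi$, there are at most $b^5$ points where $h+\phi$ is within $4b$ of its maximum.
\end{lem}

\begin{proof}
Let $h$ vanish at the left endpoint. Cut the interval into blocks of length $\lceil b^3\rceil$, and let $M_i$ be the maximum of $h+\phi$ on block $i$. Condition on the walk up to the end of block $i-2$. Then $M_i=S+M'$, where $S$ is the increment of $h$ over block $i-1$ and $M'$ is independent of $S$.

Let $d$ be the least even integer larger than $4b$. For $|j|\le cb^2$ we have $\pp(S=j)\le2\pp(S=j+d)$, while $\pp(|S|>cb^2)\le Ce^{-c'b}$. So for every level $\lambda$, conditionally,
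\[\pp(\lambda-4b\le M_i\le\lambda)\le2\pp(M_i>\lambda)+Ce^{-c'b}.\]

Run through the blocks $i\ge2$ of one parity. Start a process at $1$, multiply it by $3/2$ when $M_i\in[\lambda-4b,\lambda]$, and set it to $0$ when $M_i>\lambda$. Its mean grows by a factor at most $1+Ce^{-c'b}$ at each step. So the probability that the maximum equals $\lambda$ and $b$ of these blocks come within $4b$ of it is at most $2(2/3)^b$. Sum over the two parities and the at most $2R+1$ possible values of $\lambda$. The remaining outcomes have at most $(2b+1)\lceil b^3\rceil\le b^5$ near-maximizers.
\end{proof}

\subsection{Two exponents}

For $h(0)=0$ define $\sigma_\ell(h)=\pp(\psi(z)\le h(z)+4b\ \forall|z|\le\ell\mid h)$.

\begin{lem}\label{lem:cone}
For $b^{40}\le\ell\le r/2\le N$ we have
\begin{gather}
\ee\,\sigma_r(-h)^2\le Cb^3r^{-3/2},\label{eq:c1}\\
\ee\big[\sigma_r(-h)^2\sigma_\ell(h)\big]\le Cb^9\ell^{-3/2}r^{-3/2},\label{eq:c2}\\
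\ee\min\{\ell\sigma_\ell(h),1\}\le C\ell^{-1/100}.\label{eq:c3}
\end{gather}
\end{lem}

\begin{proof}
By \cite{KMT76}, each walk can be coupled to stay within $b$ of a Brownian motion on $[-2N,2N]$, with overwhelming probability. So we may assume that all paths are Brownian, after replacing $4b$ by $6b$. The two sides of the origin are independent.

Planar Brownian motion started at distance $\rho$ from the tip of a wedge of angle $\omega$ stays in the wedge for time $\tau$ with probability at most $C(\rho/\sqrt\tau)^{\pi/\omega}$ \cite{Spi58}. Let $\psi_1,\psi_2,\psi_3$ be independent copies of $\psi$. The conditions $\psi_1,\psi_2\le-h+6b$ describe a wedge of angle $2\pi/3$. This gives $C(b/\sqrt r)^{3/2}$ on each side, and hence \eqref{eq:c1}.

The conditions $\psi_1\le-h+6b$ and $\psi_3\le h+6b$ say that three paths do not intersect. They describe a wedge of angle $\pi/3$, so on $[0,\ell]$ they hold with probability at most $C(b/\sqrt\ell)^3$. At time $\ell$ all paths are within $b\sqrt\ell$ of the origin with overwhelming probability. From there, the conditions on $\psi_1$ and $\psi_2$ hold on $[\ell,r]$ with probability at most $C(b\sqrt{\ell/r})^{3/2}$. Multiplying and squaring gives \eqref{eq:c2}.

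The bound \eqref{eq:c3} is a form of the fact that a quenched random wall raises the persistence exponent \cite{MM18}. We give a direct proof. The wedge of angle $\pi/3$ gives $\ee[\sigma_\ell(h)\sigma_\ell(-h)]\le Cb^6\ell^{-3}$. By Markov's inequality and symmetry, $\pp(\sigma_\ell(h)\le\ell^{-7/5})\ge1/4$.

Let $\Phi$ be the standard normal distribution function. Translating a set by a Cameron--Martin vector changes $\Phi^{-1}$ of its Gaussian measure by at most the norm of that vector. So $\Phi^{-1}(\sigma_\ell(h))$ is $1$-Lipschitz in Cameron--Martin directions. Moreover
\[\Phi^{-1}(\ell^{-11/10})-\Phi^{-1}(\ell^{-7/5})=(\sqrt{2.8}-\sqrt{2.2}+o(1))\sqrt{\log\ell}\ge0.18\sqrt{\log\ell}\]
for large $\ell$. The Gaussian isoperimetric inequality now gives $\pp(\sigma_\ell(h)>\ell^{-11/10})\le C\ell^{-1/100}$, and \eqref{eq:c3} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sing}]
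We return to $m$-tuples $h$ with law $\nu$, and write $h_{(x)}=h(x+\cdot)-h(x)$. We omit errors of negligible mean.

Under the adjoint dynamics $-h^\beta$ is a TASEP. By \eqref{eq:var}, a flip at $x'$ changes its height at $y'$ by at most $2$, and only if $x'$ is a maximizer in the formula for $y'$. Moving $x'$ within $J_x$ and rearranging the particles there changes the maximized function by a bounded amount. Hence
\[W_x^\beta(h)\le\sum_{y'}\Pi_x^{d_\beta a,y'}(-h^\beta).\]
Put $\ell=\lfloor b^{-6}a^{2/3}\rfloor$. By Lemma \ref{lem:local} only $Cba^{2/3}$ values of $y'$ matter, and each contributes at most $2\sigma_\ell(h^\beta_{(x)})$. So
\begin{equation}\label{eq:W}
W_x^\beta(h)\le Cb^7\ell\,\sigma_\ell(h^\beta_{(x)}).
\end{equation}

For $s\le N^{1/2}$ we use only $\sum_x\ee_\nu(\Pi_x^{s,y})^2\le\ee|\cN^{s,y}|\le2b^5$. These times contribute at most $Cb^5N^{1/2}$, which is within the claimed bound.

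For $s\ge N^{1/2}$ put $r=\lfloor b^{-5}s^{2/3}\rfloor$. By Lemma \ref{lem:local} only $|x-y|\le bs^{2/3}$ matters, and there $\Pi^{s,y}_x(h^\alpha)\le2\sigma_r(-h^\alpha_{(x)})$. Thus \eqref{eq:c1} gives
\begin{equation}\label{eq:marg}
\sum_x\ee_\nu\Pi_x^{s,y}(h^\alpha)^2\le b^Cs^{-1/3}.
\end{equation}
This takes care of the term with $a^{-1}$. For the weight of the same chain, \eqref{eq:W} and \eqref{eq:c2} give
\[\sum_x\ee_\nu\big[W_x^\alpha\,\Pi_x^{s,y}(h^\alpha)^2\big]\le b^Cs^{2/3}\ell^{-1/2}r^{-3/2}\le b^Ca^{-1/3}s^{-1/3}.\]
For $\beta\ne\alpha$, the weight $W_x^\beta$ is independent of $h^\alpha$ under $\nu$. So \eqref{eq:W}, \eqref{eq:c3} and \eqref{eq:marg} give
\[\sum_x\ee_\nu\big[\min\{W_x^\beta,1\}\,\Pi_x^{s,y}(h^\alpha)^2\big]\le b^Ca^{-1/150}s^{-1/3}.\]
Summing over $\beta$ and integrating over $s\le CN$ completes the proof.
\end{proof}

\end{document}
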